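\documentclass[11pt]{amsart}
\usepackage{geometry,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\Gamma}
\newcommand{\n}{\mathfrak n}
\newcommand{\hB}{\widehat B}
\newcommand{\eps}{\varepsilon}
\newcommand{\emax}{\tilde e^{\max}}
\newcommand{\esmax}{\tilde e^{*\max}}
\newcommand{\mon}{\mathsf m}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}

\title{Artin groups of infinite type: exactness and finite decomposition complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Exactness of Artin groups has been known only under restrictions on the defining graph. We use an action on a polynomial ring, together with a Kac--Moody building and two Euclidean buildings, to prove that every Artin group has finite decomposition complexity. In particular, every Artin group is exact, embeds coarsely in Hilbert space, and has split injective Baum--Connes assembly map.
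\end{abstract}

\maketitle

\section{Introduction and Background}

Our subject is the large-scale geometry of Artin groups. Let $\G$ be a finite simplicial graph with vertex set $S$ whose edges carry integer labels $m_{ij}\geq 2$, and put $m_{ij}=\infty$ when $i$ and $j$ are not adjacent. The \emph{Artin group} of $\G$ is
\[
A_\G=\langle \sigma_i,\ i\in S \mid \underbrace{\sigma_i\sigma_j\sigma_i\cdots}_{m_{ij}}=\underbrace{\sigma_j\sigma_i\sigma_j\cdots}_{m_{ij}}\ \text{ if } m_{ij}<\infty\rangle .
\]
Making each generator an involution gives the \emph{Coxeter group} $W_\G$. One says that $A_\G$ has \emph{finite type} if $W_\G$ is finite, and \emph{infinite type} otherwise.

Much of what is known in infinite type comes from actions on CAT(0) cube complexes. Charney and Morris-Wright \cite{CMW} used the clique-cube complex to show that $A_\G$ is centerless unless $\G$ is the star of a vertex, and acylindrically hyperbolic if $\G$ has at least two vertices and is not a join. As they point out, that complex is bounded when $\G$ is complete. Two preprints of OpenAI have recently treated arbitrary graphs, proving the $K(\pi,1)$-conjecture \cite{O1} and the parabolic intersection conjecture \cite{O2}. A third \cite{O3} gives an Artin group which is not CAT(0). The large-scale geometry of a general Artin group is not settled by these results, and the following questions have remained open.
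\medskip

\noindent{\bf Questions:} Let $A_\G$ be an Artin group.
\begin{enumerate}
\item Is $A_\G$ exact? Equivalently, does it have Yu's property A, or act amenably on a compact space?
\item Does $A_\G$ have finite decomposition complexity?
\item Does $A_\G$ have finite asymptotic dimension?
\end{enumerate}
\medskip

Each of these properties implies the one before it \cite{GTY2}, and exactness already implies the Novikov conjecture and the coarse Baum--Connes conjecture \cite{Hi,Yu}. Coxeter groups have all three \cite{DJ}. Artin groups of finite type are linear \cite{CW,Di}, so they satisfy (1) and (2) by \cite{GHW,GTY1}. Guentner and Niblo \cite{GN} proved exactness in FC-type by cubical methods, and recorded Question (1) as open. Horbez and Huang \cite{HH} answered it for two-dimensional Artin groups of hyperbolic type. Artin groups that are both of large type and of hyperbolic type satisfy (3), because they are hierarchically hyperbolic \cite{HMS,BHS}.

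In this paper we answer Questions (1) and (2) for all $\G$. In Section 2 we let the Artin group act on a polynomial ring in infinitely many variables, and compute the leading terms of the resulting polynomials. In Section 3 we show that the group elements whose leading terms lie in a given finite-dimensional space form a set of finite asymptotic dimension (Theorem \ref{thm:window}). In Section 4 we cut the group into such sets by mapping it to buildings, and conclude that \emph{every Artin group has finite decomposition complexity} (Theorem \ref{thm:main}). The last section deduces exactness and its consequences. We do not settle Question (3).

The proof depends on one theorem of the preprint \cite{O2}, stated below as Theorem \ref{thm:detect}. The braid symmetries we use are due to Kashiwara, Kim, Oh and Park \cite{KKOP}, and their combinatorial form first appeared in \cite{Pa}. Cutting a group up with buildings is the method of Guentner, Tessera and Yu for linear groups \cite{GTY1}. The matrices in Section 3 imitate the $g$-vector matrices of cluster theory \cite{FZ}, and we use them through the observation of Benjamini, Schramm and Tim\'ar \cite{BST} that asymptotic dimension is monotone under injective Lipschitz maps of bounded geometry spaces.

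\section{Introducing the Extended Crystal}

We begin with the result of \cite{O2}. Add two vertices $o,o'$ to $\G$ (called $f,o$ there), and join each of them to all other vertices by edges labeled 3. Section 2 of \cite{O2} constructs a finite set $I$, a coloring $I\to S\cup\{o,o'\}$, and a complex graded algebra $Z=Z^0\oplus Z^1\oplus Z^2$ of zigzag type. This means that $Z^0$ is spanned by orthogonal idempotents $1_i$, $i\in I$, that $Z^2$ is the sum of the lines $1_iZ^21_i$, and that $Z$ has a nondegenerate symmetric trace supported on $Z^2$. The integers
\[c_{ij}=2\delta_{ij}-\dim 1_iZ^11_j\]
form a symmetric generalized Cartan matrix with entries $\geq-2$, and $c_{ij}=0$ for distinct vertices of the same color. If all $m_{ij}$ lie in $\{2,3,\infty\}$, then $I=S\cup\{o,o'\}$, and $c_{ij}=0,-1,-2$ according as $m_{ij}=2,3,\infty$.

Let $\mathcal K$ be the homotopy category of bounded complexes of finitely generated graded projective $Z$-modules, and put $P_i=Z1_i$. The twists
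\[\Sigma_i(X)=\operatorname{Cone}(P_i\otimes 1_iX\to X)\]
are autoequivalences. They commute if $c_{ij}=0$ and satisfy the braid relation of length three if $c_{ij}=-1$.

\begin{theorem}[\cite{O2}]\label{thm:detect}
Letting $\sigma_s$ act as the product of the $\Sigma_i$ of color $s$ defines an action of $A_\G$ on the isomorphism classes of $\mathcal K$. Only the identity fixes every $P_i$ of color $o$.
\end{theorem}

The second assertion is the identity $H(S,1)=A_X$ of \cite[\S1.2]{O2}, with $X=\emptyset$.

\begin{lemma}\label{lem:unfold}
Every Artin group embeds in one for which all $m_{ij}$ lie in $\{2,3,\infty\}$.
\end{lemma}

\begin{proof}
Let $\G'$ have as vertices the elements of $I$ with color in $S$, with $m_{ij}=2,3,\infty$ according as $c_{ij}=0,-1,-2$. Replace each $\sigma_s$ by the product of the generators of color $s$. The two sides of a defining relation of $A_\G$ become reduced words for the same element of $W_{\G'}$ (\cite[\S2.3]{O2}, see also \cite{Cr}), so we obtain a homomorphism $A_\G\to A_{\G'}$. The faithful action of Theorem \ref{thm:detect} factors through it.
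\end{proof}

From now until Theorem \ref{thm:main} we assume that all $m_{ij}$ lie in $\{2,3,\infty\}$. We write $A=A_\G$ and give $A$ and its subsets the left-invariant word metric.

Let $\mathfrak g$ be the Kac--Moody algebra of $(c_{ij})_{i,j\in I}$ over $\Q$, with positive part $\n$ and simple reflections $s_i$. Let $B=B(\infty)$ be Kashiwara's crystal, with highest element $1$, operators $\tilde e_i,\tilde f_i,\eps_i$, and their starred versions. We write $\dim b$ for minus the weight of $b$, and $\hgt b$ for the sum of its coordinates in the simple roots. Put $\emax_ib=\tilde e_i^{\,\eps_i(b)}b$, and define $\esmax_i$ likewise. Saito's reflection \cite{Sa} is the bijection $\mathsf s_i:\{\eps_i=0\}\to\{\eps_i^*=0\}$ determined by $\emax_i\mathsf s_ib=\esmax_ib$ and $\dim\mathsf s_ib=s_i\dim b$.

\begin{definition}
The \emph{extended crystal} $\hB$ is the set of sequences $b=(b_k)_{k\in\Z}$ in $B$ with $b_k=1$ for almost all $k$. We call $b_k$ the $k$th \emph{layer}. For $i\in S$, define a permutation $\sigma_i$ of $\hB$ by
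\[(\sigma_ib)_k=(\tilde f_i^*)^{\eps_i(b_{k-1})}\,\mathsf s_i(\emax_ib_k).\]
Let $b^o\in\hB$ have $\tilde f_o1$ in layer $0$ and $1$ in all other layers.
\end{definition}

Equivalently, $b'=\sigma_ib$ is determined by the conditions
\begin{equation}\label{eq:crystal}
\eps_i^*(b'_k)=\eps_i(b_{k-1}),\qquad \emax_i\esmax_ib'_k=\esmax_i\emax_ib_k,\qquad \dim\esmax_ib'_k=s_i\dim\emax_ib_k .
\end{equation}

Next we describe the polynomial ring. Let $U$ be the pro-unipotent group of $\n$, with simple root subgroups $x_i(\cdot)$. Its coordinate ring $\Q[U]$ is the graded dual of the enveloping algebra of $\n$. It is a polynomial ring graded by height. Let $a_i$ be the additive character of $U$ with $a_i(x_j(z))=\delta_{ij}z$. Let $U_i$ be its kernel and $\n_i\subset\n$ the corresponding ideal. The Tits lifts $\dot s_i$ of the $s_i$ satisfy the braid relations, and $\dot s_i$ normalizes $U_i$. There are two mutually inverse standard families of such lifts, and we fix one in (Q2) below.

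\begin{definition}
Let $R=\bigotimes_{k\in\Z}\Q[U]$ be the ring of polynomial functions of a sequence $u=(u_k)_{k\in\Z}$ in $U$, and put $a_{i,k}=a_i(u_k)$. For $i\in S$, write $u_k=u_k'\,x_i(a_{i,k})$ with $u_k'\in U_i$, and set
\begin{equation}\label{eq:tau}
\tau_i(u)_k=x_i(a_{i,k+1})\;\dot s_iu_k'\dot s_i^{-1}.
\end{equation}
Define an automorphism $\sigma_i$ of $R$ by $\sigma_i\psi=\psi\circ\tau_i$.
\end{definition}

For example, $\sigma_ia_{i,k}=a_{i,k+1}$. If $c_{ij}=-1$ and $\psi=\sigma_ia_{j,0}$, then $\sigma_i\psi=a_{i,1}\psi-a_{j,0}$. The automorphisms $\sigma_i$ commute with the shift $\theta$ that sends functions of $u_k$ to functions of $u_{k+1}$.

The two constructions are the specializations at $q=0$ and $q=1$ of a single one. Let $\mathcal A$ be the quantum unipotent coordinate ring, with dual canonical basis $\{G(b)\}_{b\in B}$, and put $\langle i^n\rangle=G(\tilde f_i^n1)$. We follow the conventions of \cite{KKOP} and use the following facts.

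\begin{itemize}
\item[(Q1)] If $\eps_i(b)=0$, then $\langle i^n\rangle G(b)\in G(\tilde f_i^nb)+\sum_{\eps_i(b')<n}q\Z[q]\,G(b')$. The starred statement holds for $G(b)\langle i^n\rangle$ when $\eps_i^*(b)=0$. Lusztig's symmetry $\mathsf S_i$ sends $G(b)$ to $G(\mathsf s_ib)$ when $\eps_i(b)=0$. See \cite{Ki,Lu2,Sa}.

\item[(Q2)] At $q=1$ the $G(b)$ become a basis of $\Q[U]$, and $\langle i^n\rangle$ becomes $a_i^n$. The $G(b)$ with $\eps_i(b)=0$ span the functions $y$ invariant under left multiplication by $x_i(\cdot)$. For these, $(\mathsf S_iy)(u'x_i(z))=y(\dot s_iu'\dot s_i^{-1})$ for $u'\in U_i$, with one of the two choices of Tits lifts. See \cite[Chapters 33, 37, 38]{Lu1}.

\item[(Q3)] The bosonic extension $\widehat{\mathcal A}$ is a $\Q(q^{1/2})$-algebra containing copies $\varphi_k(\mathcal A)$, $k\in\Z$. The products
\[\mon(b)=\cdots\varphi_1(G(b_1))\,\varphi_0(G(b_0))\,\varphi_{-1}(G(b_{-1}))\cdots,\qquad b\in\hB,\]
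form a basis. It has automorphisms $T_i$ satisfying the braid relations, with $T_i\varphi_k(\langle i^n\rangle)=\varphi_{k+1}(\langle i^n\rangle)$, and $T_i\varphi_k(G(b))=\varphi_k(\mathsf S_iG(b))$ when $\eps_i(b)=0$. See \cite{KKOP}.

\item[(Q4)] Write $b'\prec b$ if $\hgt b_k'\leq\hgt b_k$ for all $k$, with at least one strict inequality. The twisted bar involution $c$ of $\widehat{\mathcal A}$ is semilinear for $q^{1/2}\mapsto q^{-1/2}$ and commutes with the $T_i$. Moreover, $c(\mon(b))-\mon(b)$ is a linear combination of the $\mon(b')$ with $b'\prec b$. See \cite{KKOP0,KKOP}.
\end{itemize}

The last assertion can be read off from the defining relations
\[f_{i,k}f_{j,l}=q^{(-1)^{l-k+1}c_{ij}}f_{j,l}f_{i,k}+\delta_{ij}\delta_{l,k+1}(1-q^2)\qquad(k<l).\]
Indeed, $c$ fixes each $\varphi_k(G(b_k))$, and $c(xy)=q^{(\operatorname{wt}x,\operatorname{wt}y)}c(y)c(x)$. Restoring the order of the layers cancels this power of $q$, and every correction term deletes a pair of generators. We make no use of the global basis of $\widehat{\mathcal A}$.

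Let $\mathcal L$ be the $\Z[q]$-span of the $\mon(b)$. We identify $\Q\otimes\mathcal L/(q-1)\mathcal L$ with $R$ by sending $\mon(b)$ to the function $\prod_kG(b_k)(u_k)$, again denoted $\mon(b)$.

\begin{lemma}\label{lem:action}
We have $T_i\mathcal L=\mathcal L$. Modulo $q$, the map $T_i$ permutes the $\mon(b)$ by $\sigma_i$, and at $q=1$ it is the automorphism $\sigma_i$ of $R$. Hence $A$ acts on $\hB$ and on $R$.
\end{lemma}

\begin{proof}
With $k$ decreasing from left to right, put
\[\mon_i(b)=\prod_k\varphi_k\bigl(\langle i^{\eps_i(b_k)}\rangle\,G(\emax_ib_k)\bigr),\qquad \mon_i^*(b)=\prod_k\varphi_k\bigl(G(\esmax_ib_k)\,\langle i^{\eps_i^*(b_k)}\rangle\bigr).\]
By (Q1), both families are bases of $\mathcal L$ congruent to $\mon(b)$ modulo $q$. The map $T_i$ moves $\langle i^{\eps_i(b_k)}\rangle$ from the left end of layer $k$ to the right end of layer $k+1$, so no factors need to be reordered. Thus $T_i\mon_i(b)=\mon_i^*(\sigma_ib)$. This proves the first two assertions. By (Q2), the specialization of this formula at $q=1$ is composition with \eqref{eq:tau}.
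\end{proof}

We now define leading terms, using the string parametrization \cite{BZ,Kav}. Fix a sequence $i_1,i_2,\dots$ in which each element of $I$ occurs infinitely often. The \emph{string} of $b\in B$ is
\[\bigl(\eps_{i_1}(b),\ \eps_{i_2}(\emax_{i_1}b),\ \eps_{i_3}(\emax_{i_2}\emax_{i_1}b),\ \dots\bigr).\]
It has sum $\hgt b$ and determines $b$. Recording the strings of all layers gives an injection
\[\nu:\hB\longrightarrow\Lambda=\bigoplus_{k\in\Z,\ j\geq1}\Z .\]
Order $\Lambda$ first by the sum of the coordinates and then lexicographically, the indices $(k,j)$ being themselves ordered lexicographically. This total order is compatible with addition, and $b'\prec b$ implies $\nu(b')<\nu(b)$.

For $0\neq\psi\in R$, substitute $u_k=x_{i_1}(t_{k,1})x_{i_2}(t_{k,2})\cdots$. The result is a nonzero formal series of bounded degree involving finitely many $k$, so it has a largest exponent $\nu(\psi)\in\Lambda$. Clearly $\nu(\psi\psi')=\nu(\psi)+\nu(\psi')$. The function $z\mapsto G(b)(x_i(z)u)$ has leading term $z^{\eps_i(b)}G(\emax_ib)(u)$, and therefore $\nu(\mon(b))=\nu(b)$. So $\nu(\psi)$ is the largest $\nu(b)$ for which $\mon(b)$ occurs in $\psi$.

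\begin{lemma}\label{lem:leading}
Let $\mathcal F\subset\hB$ be a finite set such that $b'\prec b\in\mathcal F$ implies $b'\in\mathcal F$. Let $R_{\mathcal F}\subset R$ be the span of the $\mon(b)$, $b\in\mathcal F$. Then for all $\beta\in A$,
\[\nu(\beta R_{\mathcal F}\smallsetminus\{0\})=\nu(\beta\mathcal F).\]
In particular, $\nu(\beta a_{o,0})=\nu(\beta b^o)$.
\end{lemma}

\begin{proof}
In the exterior power of $\widehat{\mathcal A}$, write
\[\omega=\bigwedge_{b\in\mathcal F}\beta\,\mon(b)=\sum_J\omega_J\bigwedge_{b\in J}\mon(b),\]
where $J$ runs over the subsets of $\hB$ of size $|\mathcal F|$. By Lemma \ref{lem:action}, $\omega_J\in\Z[q]$, and $\omega_J(0)\neq0$ only for $J=\beta\mathcal F$. By (Q4), $c$ is unitriangular on the span of the $\mon(b)$, $b\in\mathcal F$, and commutes with $\beta$. Hence $c(\omega)=\omega$.

Order the sets $J$ lexicographically by their $\nu$-values, comparing largest elements first. Then $c$ is unitriangular on the exterior power as well. For the largest $J$ with $\omega_J\neq0$, it follows that $\omega_J(q)=\omega_J(q^{-1})$. A polynomial with this property is constant. Hence $J=\beta\mathcal F$, and $J$ is still the largest nonzero Pl\"ucker coordinate at $q=1$. By row reduction, the largest nonzero Pl\"ucker coordinate of a subspace is the set of leading terms of its elements.

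For the last statement take $\mathcal F=\{1,b^o\}$, and note that $\beta a_{o,0}$ is not constant.
\end{proof}

It remains to transfer Theorem \ref{thm:detect} to $\hB$. The next proof is a derived form of the comparison between reflection functors and Saito's reflections due to Baumann and Kamnitzer \cite{BK}. The rigidity argument in it is the one used by Ishii and Uehara \cite{IU}.

\begin{lemma}\label{lem:free}
The stabilizer of $b^o$ in $A$ is trivial.
\end{lemma}

\begin{proof}
Define the \emph{level} of a shifted projective in a complex to be the sum of its cochain degree and its internal degree. In a minimal complex, the components of the differential in $Z^1$ preserve the level and those in $Z^2$ lower it by one. The resulting filtration is that of a bounded $t$-structure on $\mathcal K$. Its heart $\mathcal H$ consists of the linear complexes of level zero \cite{MOS,HL}. We write $H^kX\in\mathcal H$ for the cohomology objects.

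Choose dual bases $a,a^*$ of opposite spaces $1_iZ^11_j$ and $1_jZ^11_i$. An object of $\mathcal H$ is then a finite-dimensional graded representation $(m_a)$ of the doubled quiver with $\sum_am_{a^*}m_a=0$ at each vertex. Fix an orientation of the quiver, and multiply $m_a$ by $(-1)^{\deg}$ for each positively oriented $a$. This identifies $\mathcal H$ with the finite-dimensional graded modules over the preprojective algebra $\Pi$, and $P_i$ with the simple module at $i$.

Write $\Hom^n(X,Y)$ for the sum of the spaces $\Hom(X,Y'[n])$ over all level-preserving shifts $Y'$ of $Y$. Then $\Hom^n(P_i,P_j)=1_iZ^n1_j$. So on $\mathcal H$ the functor $\Hom^n$ vanishes for $n\notin\{0,1,2\}$, and $\Hom^1$ is $\operatorname{Ext}^1_\Pi$. For $X=\beta P_o$ we have $\Hom^1(X,X)=0$. The spectral sequence
\[E_2^{p,r}=\bigoplus_k\Hom^p(H^kX,H^{k+r}X)\ \Longrightarrow\ \Hom^{p+r}(X,X)\]
has three columns, so the middle one survives. Thus each $H^kX$ is a rigid nilpotent $\Pi$-module, and so has a dense orbit in an irreducible component of Lusztig's nilpotent variety.

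Kashiwara and Saito \cite{KS} identify these components with the elements of $B$. Write $[M]\in B$ for the component in which $M$ has a dense orbit, if there is one. Let $\operatorname{rad}_iM$ be the kernel of the map from $M$ to its largest quotient that is a sum of copies of $P_i$, and let $\operatorname{soc}_iM$ be its largest submodule that is such a sum. By the construction in \cite{KS}, $\eps_i[M]$ and $\eps_i^*[M]$ are the multiplicities of $P_i$ in the top and the socle of $M$, and
\[\emax_i[M]=[\operatorname{rad}_iM],\qquad \esmax_i[M]=[M/\operatorname{soc}_iM].\]
We claim that the map $X\mapsto([H^kX])_k$ from the orbit of $P_o$ to $\hB$ is equivariant.

The object $\Sigma_iP_i$ is a shift of $P_i$ of level one. Now suppose that $M'\in\mathcal H$ has no $P_i$ in its top. The complex $1_iM'$ has the form $M'_i\to\bigoplus_{i\to j}M'_j\to M'_i$ with surjective last map, so $\Hom^2(P_i,M')=0$. The defining triangle shows that $\Sigma_iM'$ lies in $\mathcal H$ and is an extension
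\[0\to M'/\operatorname{soc}_iM'\to\Sigma_iM'\to P_i\otimes\Hom^1(P_i,M')\to0 .\]
Therefore $\operatorname{rad}_i\Sigma_iM'=M'/\operatorname{soc}_iM'$ and $\dim\Sigma_iM'=s_i\dim M'$. Also $\operatorname{soc}_i\Sigma_iM'=0$, since $\Sigma_i^{-1}P_i$ has level $-1$.

Refine the cohomology filtration of $X$ by the submodules $M'_k=\operatorname{rad}_iH^kX$, whose quotients are $P_i^{\oplus n_k}$, say. Apply $\Sigma_i$ and regroup consecutive terms. This gives exact sequences
\[0\to P_i^{\oplus n_{k-1}}\to H^k(\Sigma_iX)\to\Sigma_iM'_k\to0 ,\]
in which the first term is $\operatorname{soc}_iH^k(\Sigma_iX)$. These are exactly the conditions \eqref{eq:crystal}, and the claim follows.

If $\beta b^o=b^o$, then the minimal complex of $\beta P_o$ is a single shifted copy of $P_o$, of level zero. Twists at vertices of $S$ do not change the coefficient of $P_o$ in the graded Grothendieck group, so the shift is trivial. Hence $\beta=1$ by Theorem \ref{thm:detect}.
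\end{proof}

\section{Subsets of Finite Asymptotic Dimension}

The \emph{$\rho$-components} of a metric space are the classes of the equivalence relation generated by $d(x,y)\leq\rho$. A space has \emph{asymptotic dimension at most $n$} if, for each $\rho$, it can be colored with $n+1$ colors so that the $\rho$-components of each color have uniformly bounded diameter. For a finite-dimensional subspace $E\subset\Lambda\otimes\Q$, put
\[A(E)=\{\beta\in A\mid \nu(\beta b^o)\in E\}.\]

In this section we show that $A(E)$ has finite asymptotic dimension. The proof rests on two lemmas. The first says that each $\beta$ determines a convex size function on the set $\mathcal S=\nu(\hB)\subset\Lambda$. The second says that small vectors have small determinants. For $b\in\hB$ and $\beta\in A$, define
\[|b|=\sum_k2^{|k|}\hgt b_k,\qquad \|\nu(b)\|_\beta=|\beta^{-1}b| .\]
Let $N(D)$ be the number of $b\in\hB$ with $|b|\leq D$. It is finite, and for every $\beta$ exactly $N(D)$ points $x\in\mathcal S$ have $\|x\|_\beta\leq D$.

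\begin{lemma}\label{lem:gauge}
There is a constant $C\geq 2$ such that the following hold for all $\beta\in A$.
\begin{enumerate}
\item $\|x\|_{\beta\sigma_i^{\pm1}}\leq C\|x\|_\beta$ for $x\in\mathcal S$ and $i\in S$.
\item If $x,y\in\mathcal S$, then $x+y\in\mathcal S$ and $\|x+y\|_\beta\leq\|x\|_\beta+\|y\|_\beta$.
\item If $x\in\Lambda$ and $nx\in\mathcal S$ for some integer $n\geq1$, then $x\in\mathcal S$ and $\|nx\|_\beta=n\|x\|_\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:crystal}, the height of the $k$th layer of $\sigma_i^{\pm1}b$ is at most a constant times $\hgt b_k+\hgt b_{k\mp1}$. This gives (1).

Let $R_D$ be the span of the $\mon(b)$ with $|b|\leq D$. This is the degree filtration for a grading of $R$, so $R_DR_{D'}\subset R_{D+D'}$. By Lemma \ref{lem:leading},
\[\{x\in\mathcal S:\|x\|_\beta\leq D\}=\nu(\beta R_D\smallsetminus\{0\}).\]
Since $\nu$ takes products to sums, (2) follows.

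For (3) we use Kashiwara's similarity map $b\mapsto n\cdot b$ on $B$ \cite{K2}. It fixes $1$, multiplies $\dim$ and $\eps_i$ by $n$, and intertwines $\tilde f_i$ with $\tilde f_i^{\,n}$. By the tensor product rule, it is compatible with the crystal embedding $B\to B\otimes B_i$ of \cite{K1}, which records $\esmax_ib$ and $\eps_i^*(b)$. So it also multiplies $\eps_i^*$ by $n$ and commutes with $\esmax_i$. Apply it to each layer. By \eqref{eq:crystal}, the resulting map on $\hB$ commutes with $A$. Moreover, $\nu(n\cdot b)=n\nu(b)$ and $|n\cdot b|=n|b|$.

Now suppose that $nx\in\mathcal S$, and define $b$ by $b_k=\tilde f_{i_1}^{\,x_{k,1}}\tilde f_{i_2}^{\,x_{k,2}}\cdots1$. An element of $B$ is recovered from its string by this formula, so $\nu^{-1}(nx)=n\cdot b$. Thus $nx=n\nu(b)$, that is, $x=\nu(b)$. Finally, $\|nx\|_\beta=|n\cdot\beta^{-1}b|=n\|x\|_\beta$.
\end{proof}

\begin{lemma}\label{lem:det}
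Let $x_1,\dots,x_l\in\mathcal S$ be linearly independent, with span $E'$, and suppose that $\|x_j\|_\beta\leq D$ for all $j$. Then their determinant with respect to a basis of $\Lambda\cap E'$ has absolute value at most $N(lD)$.
\end{lemma}

\begin{proof}
The absolute value of the determinant is the number of points $y=\sum\lambda_jx_j$ in $\Lambda$ with $0\leq\lambda_j<1$. Let $n$ be a common denominator of the $\lambda_j$. By Lemma \ref{lem:gauge}(2), $ny\in\mathcal S$ and $\|ny\|_\beta\leq nlD$. By Lemma \ref{lem:gauge}(3), $y\in\mathcal S$ and $\|y\|_\beta\leq lD$.
\end{proof}

We can now map pieces of $A(E)$ injectively into groups of matrices.

\begin{theorem}\label{thm:window}
If $E$ is finite-dimensional, then $A(E)$ has finite asymptotic dimension.
\end{theorem}

\begin{proof}
Let $m=\dim E$; we may assume that $m\geq1$. Give each $GL_l(\R)$, $l\leq m$, a proper left-invariant metric. These groups have finite asymptotic dimension \cite{CG}, and we let $n$ be a common bound. We show that the asymptotic dimension of $A(E)$ is less than $m(n+1)$.

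Fix an integer $\rho\geq1$, and put $L=C^\rho$. For $\beta\in A(E)$, let $E_j(\beta)$ be the span of the points $x\in\mathcal S\cap E$ with $\|x\|_\beta\leq L^j$. The nonzero vector $x_\beta=\nu(\beta b^o)$ has $\|x_\beta\|_\beta=1$, so
\[0\neq E_0(\beta)\subset E_1(\beta)\subset\dots\subset E_m(\beta)\subset E .\]
Hence $E_j(\beta)=E_{j+1}(\beta)$ for some $j<m$. Call the least such $j$ the \emph{type} of $\beta$. If $\beta,\beta'$ both have type $j$ and $d(\beta,\beta')\leq\rho$, then Lemma \ref{lem:gauge}(1) gives
\[E_j(\beta)\subset E_{j+1}(\beta')=E_j(\beta'),\]
and the reverse inclusion holds by symmetry.

Let $Y$ be a $\rho$-component of the set of elements of type $j$. We have shown that $E'=E_j(\beta)$ is the same for all $\beta\in Y$. Let $l=\dim E'$, and fix a basis of $\Lambda\cap E'$. For each $\beta\in Y$, extend $x_\beta$ to a basis of $E'$ consisting of points $x\in\mathcal S$ with $\|x\|_\beta\leq L^j$. Let $g_\beta$ be the integer $l\times l$ matrix with these columns. The map $\beta\mapsto g_\beta$ is injective, because the first column determines $\beta$ by Lemma \ref{lem:free}.

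Put $N_0=N(mL^m)$. By Lemma \ref{lem:det}, $1\leq|\det g_\beta|\leq N_0$. If $\beta,\beta'\in Y$ and $d(\beta,\beta')\leq\rho$, then all columns of $g_\beta$ and $g_{\beta'}$ satisfy $\|x\|_\beta\leq L^m$. By Lemma \ref{lem:det} and Cramer's rule, the entries of $g_\beta^{-1}g_{\beta'}$ are at most $N_0$ in absolute value. The same is true of its inverse. Hence $d(g_\beta,g_{\beta'})\leq\rho'$ for a constant $\rho'$ that does not depend on $Y$.

For arbitrary $\beta,\beta'\in Y$, the entries of $g_\beta^{-1}g_{\beta'}$ lie in $\frac1{N_0!}\Z$. So for every $\Delta$ there is a bound $N_1(\Delta)$, independent of $Y$, on the number of matrices $g_\beta$, $\beta\in Y$, in a set of diameter $\Delta$.

Color each $GL_l(\R)$ with $n+1$ colors so that monochromatic $\rho'$-components have diameter at most some $\Delta$. Give $\beta\in A(E)$ the pair consisting of its type and the color of $g_\beta$. A monochromatic $\rho$-component lies in a single $Y$ and maps injectively into a monochromatic $\rho'$-component. It therefore has at most $N_1(\Delta)$ points, and its diameter is at most $\rho N_1(\Delta)$.
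\end{proof}

\section{Finite Decomposition Complexity}

Finite decomposition complexity was introduced by Guentner, Tessera and Yu \cite{GTY1}.

\begin{definition}
Let $\mathfrak D$ be the smallest class of families of metric spaces which contains the uniformly bounded families and has the following closure property. A family $\mathcal X$ belongs to $\mathfrak D$ if, for every $\rho$, there is $\mathcal Y\in\mathfrak D$ such that each member of $\mathcal X$ is a union of two subsets, each a $\rho$-disjoint union of members of $\mathcal Y$. A space $X$ has \emph{finite decomposition complexity} (FDC) if $\{X\}\in\mathfrak D$.
\end{definition}

FDC passes to subgroups. We also need the following facts from \cite[Sections 3 and 4]{GTY2}; for (D1) see also \cite{Kas}.
\begin{itemize}
\item[(D1)] A metric space of finite asymptotic dimension has FDC.
\item[(D2)] Suppose that for each $\rho$, all $\rho$-components of $X$ are isometric to subspaces of one space with FDC. Then $X$ has FDC.
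\item[(D3)] Let $X\to X'$ be Lipschitz, where $X'$ has FDC. Suppose that for each $n$, all preimages of sets of diameter at most $n$ are isometric to subspaces of one space with FDC. Then $X$ has FDC.
\end{itemize}
The targets in (D3) will be supplied by the following theorem, which does not require local finiteness.

\begin{theorem}[Dymara and Schick \cite{DS}]\label{thm:DS}
Every building of finite rank has finite asymptotic dimension.
\end{theorem}

Our aim is to reach sets on which $\beta a_{o,0}$ involves only finitely many of the variables of $R$. One building will bound the heights of these variables, and two more will bound their layers.

Let $F$ be the fraction field of $R$. Let $\mathbf G(F)$ be the minimal Kac--Moody group of $\mathfrak g$ over $F$, with Borel subgroup $\mathbf B$ (see \cite{Ma}). Let $\mathcal X=\mathbf G(F)/\mathbf B$ be the set of chambers of its building, with the gallery metric and base chamber $C_0=\mathbf B$. Since $A$ acts on $F$, the group $\mathbf G(F)\rtimes A$ acts isometrically on $\mathcal X$ and semilinearly on $\mathfrak g\otimes F$. For $i\in S$, put $h_i=\dot s_i\,x_i(a_{i,0})\in\mathbf G(F)$.

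\begin{lemma}\label{lem:building}
The assignment $\sigma_i\mapsto(h_i^{-1},\sigma_i)$ extends to a homomorphism $\beta\mapsto\hat\beta$ from $A$ to $\mathbf G(F)\rtimes A$. The map $\beta\mapsto\hat\beta C_0$ is $1$-Lipschitz.
\end{lemma}

\begin{proof}
If $c_{ij}=0$, then $\sigma_i$ fixes $h_j$, $\sigma_j$ fixes $h_i$, and $h_i,h_j$ commute. Suppose that $c_{ij}=-1$. We must show that
\begin{equation}\label{eq:braid}
\sigma_i\sigma_j(h_i)\cdot\sigma_i(h_j)\cdot h_i=\dot s_ix_i(z_3)\,\dot s_jx_j(z_2)\,\dot s_ix_i(z_1)
\end{equation}
is symmetric in $i$ and $j$, where $z_1=a_{i,0}$, $z_2=\sigma_ia_{j,0}$ and $z_3=\sigma_i\sigma_ja_{i,0}$.

The maps $\tau_i,\tau_j$ descend to sequences in the three-dimensional quotient of $U$ given by the positive roots spanned by $\alpha_i,\alpha_j$. We compute in this quotient, which we also regard as a subgroup of $\mathbf G$. Let $\bar u$ be the image of $u_0$. By \eqref{eq:tau},
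\[\bar u=u'x_i(z_1),\qquad \dot s_iu'\dot s_i^{-1}=u''x_j(z_2),\]
where $u''$ is killed by both $a_i$ and $a_j$. So $u''$ lies in the root subgroup of $\alpha_i+\alpha_j$. Since $a_i$ vanishes on $\dot s_jx_i(\cdot)\dot s_j^{-1}$, a second application of \eqref{eq:tau} gives $\dot s_ju''\dot s_j^{-1}=x_i(z_3)$. Therefore
\[\bar u=(\dot s_j\dot s_i)^{-1}x_i(z_3)(\dot s_j\dot s_i)\cdot\dot s_i^{-1}x_j(z_2)\dot s_i\cdot x_i(z_1).\]
So \eqref{eq:braid} equals $\dot s_i\dot s_j\dot s_i\,\bar u$, which is symmetric in $i$ and $j$. Finally, $\hat\sigma_iC_0=h_i^{-1}\mathbf B$ is adjacent to $C_0$.
\end{proof}

Let $Y_r\subset A$ be the set of elements joined to $1$ by an edge path in the Cayley graph all of whose vertices $\gamma$ satisfy $d(C_0,\hat\gamma C_0)\leq r$. Note that
\begin{equation}\label{eq:translate}
\beta,\beta'\in Y_r\quad\Longrightarrow\quad\beta^{-1}\beta'\in Y_{2r}.
\end{equation}
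Let $\n_{>d}$ be the sum of the root spaces of height greater than $d$, and let $U_{>d}\subset U$ be the corresponding normal subgroup. Put $R^{(d)}=\bigotimes_k\Q[U/U_{>d}]\subset R$. This is a polynomial ring with finitely many variables in each layer.

\begin{lemma}\label{lem:depth}
For every $r$ there is $d=d(r)$ such that $\beta a_{o,0}\in R^{(d)}$ for all $\beta\in Y_r$.
\end{lemma}

\begin{proof}
For $x\in\n$, let $\partial_x$ be the derivation of $F$ given by varying $u_0$ to $u_0\exp(\epsilon x)$. Extend $x\mapsto\partial_x$ linearly to $\n\otimes F$. If $x\in\n_i$, this variation leaves $a_{i,0}$ unchanged. By \eqref{eq:tau}, it multiplies $\tau_i(u)_0$ on the right by $\exp(\epsilon\Ad(h_i)x)$ and does not affect the other layers. The chain rule gives
\begin{equation}\label{eq:chain}
\sigma_i\,\partial_y\,\sigma_i^{-1}=\partial_{\hat\sigma_iy}\qquad\text{for }y\in\n_i\otimes F .
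\end{equation}
Since $\hat\sigma_i$ preserves $\n_i\otimes F$, the same formula holds with $\sigma_i^{-1}$ in place of $\sigma_i$.

An element of the Weyl group of $\mathfrak g$ sends only finitely many positive roots to negative or simple roots. So we may choose $d\geq1$ such that $w^{-1}\n_{>d}\subset\n_{>1}$ for all $w$ of length at most $r$. The ideals $\n_{>d}\otimes F$ and $\n_{>1}\otimes F$ are stable under $\mathbf B$ and under automorphisms of $F$. By the Bruhat decomposition,
\[d(C_0,\hat\gamma C_0)\leq r\quad\Longrightarrow\quad\hat\gamma^{-1}(\n_{>d}\otimes F)\subset\n_{>1}\otimes F .\]

Let $\beta\in Y_r$ and $x\in\n_{>d}$. As $\n_{>1}\subset\n_i$ for all $i$, we may apply \eqref{eq:chain} at each step of a path from $1$ to $\beta$ as in the definition of $Y_r$. This gives $\beta^{-1}\partial_x\beta=\partial_y$ with $y=\hat\beta^{-1}x\in\n_{>1}\otimes F$. But $\partial_y$ kills every $a_{o,k}$, because $a_o$ is a character. Hence $\partial_x$ kills $\beta a_{o,k}=\theta^k(\beta a_{o,0})$ for every $k$. This says that $\beta a_{o,0}$ is invariant under $U_{>d}$ in every layer.
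\end{proof}

\begin{lemma}\label{lem:Yr}
For every $r$, the set $Y_r$ has FDC.
\end{lemma}

\begin{proof}
Let $\Omega$ be the $F$-vector space of K\"ahler differentials of $F$ over $\Q$. The differentials of the variables of $R$ form a basis. The group $A$ acts semilinearly on $\Omega$, and commutes with the semilinear operator $t$ induced by the shift $\theta$. Thus $\Omega$ is a module over the skew Laurent polynomial ring $F[t^{\pm1};\theta]$. Let $d=d(r)$, and let $\Omega^{(d)}$ be spanned by the differentials of elements of $R^{(d)}$. It is a free submodule of finite rank $m=\dim U/U_{>d}$.

Let $R_{\geq k}\subset R$ consist of the functions of the layers $\geq k$, and let $\Omega_{\geq k}=t^k\Omega_{\geq0}$ be spanned by their differentials. By \eqref{eq:tau}, $\sigma_i^{\pm1}\Omega_{\geq0}\subset t^{-1}\Omega_{\geq0}$. So the $F[t;\theta]$-modules
\[M_\beta=\beta\Omega_{\geq0}\cap\Omega^{(d)}\]
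satisfy $tM_\beta\subset M_{\beta\sigma_i^{\pm1}}\subset t^{-1}M_\beta$. In particular, each $M_\beta$ lies between $t^nM_1$ and $t^{-n}M_1$ for some $n$. Completion identifies the modules with this property, preserving inclusions, with the $F[[t;\theta]]$-lattices in $\mathbb D^m$, where $\mathbb D$ is the discretely valued skew field $F((t;\theta))$.

Give the set $\mathcal X^+$ of lattices the metric
\[d(M,M')=\min\{n\geq0\mid t^nM\subset M'\subset t^{-n}M\}.\]
The classes $\{t^nM\}_{n\in\Z}$ are the vertices of the Euclidean building of $SL_m(\mathbb D)$ \cite{BT}. Recording the class of a lattice and its index relative to $M_1$ embeds $\mathcal X^+$ quasi-isometrically in the product of this building with $\Z$. By Theorem \ref{thm:DS}, $\mathcal X^+$ has finite asymptotic dimension, and $\beta\mapsto M_\beta$ is a $1$-Lipschitz map to it. Using the layers $\leq0$ and $t^{-1}$ instead, we obtain a second such map, to a space $\mathcal X^-$. We apply (D3) to the product map $Y_r\to\mathcal X^+\times\mathcal X^-$, with the maximum metric on the target.

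Suppose that $\beta,\beta'\in Y_r$ have images at distance at most $n$, and put $\gamma=\beta^{-1}\beta'$. By Lemma \ref{lem:depth}, the differential of $\beta'a_{o,0}$ lies in $M_{\beta'}$, and
\[M_{\beta'}\subset t^{-n}M_\beta\subset\beta\Omega_{\geq-n}.\]
So the differential of $\gamma a_{o,0}$ lies in $\Omega_{\geq-n}$. As the characteristic is zero, $\gamma a_{o,0}\in R_{\geq-n}$. In the same way, $\gamma a_{o,0}$ involves no layer above $n$. By \eqref{eq:translate} and Lemma \ref{lem:depth}, it also lies in $R^{(d(2r))}$. Therefore $\gamma a_{o,0}$ belongs to a polynomial subring $R'\subset R$ in finitely many variables, which depends only on $r$ and $n$.

Elements of $R$ with linearly independent values under $\nu$ are algebraically independent. Hence $\nu(R'\smallsetminus\{0\})$ spans a finite-dimensional space $E$. By Lemma \ref{lem:leading}, $\nu(\gamma b^o)=\nu(\gamma a_{o,0})\in E$, that is, $\beta'\in\beta A(E)$. So the preimage of any set of diameter at most $n$ lies in a translate of $A(E)$. By Theorem \ref{thm:window} and (D1), $A(E)$ has FDC, and (D3) applies.
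\end{proof}

\begin{theorem}\label{thm:main}
Every Artin group $A_\G$ has finite decomposition complexity.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:unfold}, we may assume that all $m_{ij}$ lie in $\{2,3,\infty\}$. Consider the Lipschitz map $A\to\mathcal X$ of Lemma \ref{lem:building}. Its target has FDC by Theorem \ref{thm:DS} and (D1). The preimage of a set of diameter at most $r$ lies in a translate of
\[V_r=\{\beta\in A\mid d(C_0,\hat\beta C_0)\leq r\},\]
so by (D3) it suffices to show that $V_r$ has FDC.

Let $\beta,\beta'$ lie in the same $\rho$-component of $V_r$. They are joined by an edge path that stays within distance $\rho$ of $V_r$. Every vertex $\gamma$ of this path satisfies $d(\hat\beta C_0,\hat\gamma C_0)\leq2r+\rho$, and so $\beta^{-1}\beta'\in Y_{2r+\rho}$. Thus each $\rho$-component of $V_r$ lies in a translate of $Y_{2r+\rho}$. The theorem now follows from Lemma \ref{lem:Yr} and (D2).
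\end{proof}

\section{Remarks on Related Conjectures}

Theorem \ref{thm:main} answers the question of Guentner and Niblo, and gives the injectivity half of the Baum--Connes conjecture.

\begin{corollary}
Let $A_\G$ be any Artin group.
\begin{enumerate}
\item $A_\G$ has property A. Equivalently, it acts amenably on a compact Hausdorff space, and $C^*_r(A_\G)$ is exact.
\item $A_\G$ embeds coarsely in Hilbert space and satisfies the coarse Baum--Connes conjecture.
\item For every subgroup of $A_\G$, the Baum--Connes assembly map with coefficients in any separable $C^*$-algebra is split injective. In particular, these groups satisfy the Novikov conjecture.
\end{enumerate}
\end{corollary}

\begin{proof}
A bounded geometry space with FDC has property A \cite{GTY2}, and the equivalences in (1) are proved in \cite{HR,Oz}. Statement (2) follows by \cite{Yu}. An amenable action restricts to an amenable action of any subgroup, so (3) follows by \cite{Hi}.
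\end{proof}

By \cite{O1}, the Salvetti complex is a classifying space for $A_\G$. So (3) exhibits the $K$-homology of this finite complex as a direct summand of $K_*(C_r^*(A_\G))$. Our methods say nothing about surjectivity of the assembly map.

Question (3) of the introduction is also left open. The building $\mathcal X$ has fixed dimension, but the rank of the Euclidean buildings in Lemma \ref{lem:Yr} grows with $r$, and the dimension of $E$ grows with $r$ and $n$. Finite decomposition complexity allows this growth, whereas a bound on asymptotic dimension does not. By the Hurewicz theorem for asymptotic dimension, it would be enough to bound the asymptotic dimension of the sets $Y_r$ independently of $r$.

\end{document}
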